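\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\W}{\mathcal W}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]

\title[Large odd solutions and single-bump breathers]{Decay of large odd solutions and nonexistence of small single-bump breathers for nonlinear wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kowalczyk, Martel and Mu\~noz proved that odd solutions of one-dimensional nonlinear wave equations converge locally to $0$ if they stay small in the energy space. We remove the smallness assumption: for any locally Lipschitz nonlinearity vanishing at $0$, a global odd solution converges locally to $0$ unless its energy norm tends to infinity. We then drop the parity assumption for the cubic Klein--Gordon equation and prove that it has no small breather with a single bump. This settles the single-bump case of a conjecture of Soffer and Weinstein. The analogous statement was known for generic nonlinearities. The case of several bumps remains open.
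\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
Let $g\colon\R\to\R$ be locally Lipschitz with $g(0)=0$, and let $G(u)=\int_0^u g$. We study the equation
\begin{equation}\label{wave}
\partial_t^2u-\partial_x^2u=g(u),\qquad (t,x)\in\R\times\R .
\end{equation}
By a solution we mean a real-valued one such that $(u,u_t)$ is continuous in time with values in $H^1\times L^2$. The Cauchy problem is locally well-posed in this space, and the energy
\[
E=\int \tfrac12u_t^2+\tfrac12u_x^2-G(u)
\]
is conserved. When $g$ is odd, odd data give odd solutions. We call \emph{breather} a nonzero solution that is periodic in time.

Kowalczyk, Martel and Mu\~noz \cite{KMM} treated $g(u)=mu+f(u)$, with $f$ odd, of class $C^1$, and $|f'(u)|\lesssim|u|^{p-1}$ near $0$ for some $p>1$. They showed that an odd solution whose $H^1\times L^2$ norm is \emph{small for all $t\ge0$} tends to $0$ on bounded intervals. Our first result needs no smallness, and it replaces parity by a condition at a single point.

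\begin{theorem}\label{TH1}
Let $u$ be a solution of \eqref{wave} on $[0,+\infty)$ such that
\begin{equation}\label{liminf}
\liminf_{t\to+\infty}\int (u_t^2+u_x^2)(t,x)\,dx<+\infty .
\end{equation}
Assume that $u$ is odd in $x$ or, more generally, that
\begin{equation}\label{node}
u(\cdot,x_0)\in L^2(0,+\infty)\cap L^\infty(0,+\infty)\quad\text{for some }x_0\in\R .
\end{equation}
Then, for every bounded interval $I$,
\begin{equation}\label{decay}
\lim_{t\to+\infty}\|(u,u_t)(t)\|_{H^1(I)\times L^2(I)}=0,\qquad
\int_0^{+\infty}\|(u,u_t)(t)\|_{H^1(I)\times L^2(I)}^2\,dt<+\infty .
\end{equation}
In particular, \eqref{wave} has no odd breather of any size, and no breather vanishes identically on a line $x=x_0$.
\end{theorem}

Neither hypothesis can be dropped. Condition \eqref{node} follows from \eqref{decay} by the Sobolev inequality, and it fails for the sine-Gordon breathers. As for \eqref{liminf}, the odd function $\int_0^{1/2}e^{t\sqrt{1-k^2}}\sin(kx)\,dk$ solves \eqref{wave} with $g(u)=u$ and tends to $+\infty$ at $x=1$. For the usual models, however, \eqref{liminf} is automatic.

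\begin{corollary}\label{COR}
Let $g$ be odd.
\begin{enumerate}
\item[(i)] If $G\le0$ on $\R$, then the solution with any odd data in $H^1\times L^2$ is global and satisfies \eqref{decay}.
\item[(ii)] If $ug(u)\ge(2+\eta)G(u)$ on $\R$ for some $\eta>0$, then every odd solution either blows up in finite positive time or satisfies \eqref{decay}.
\end{enumerate}
\end{corollary}

Part (i) covers the sine-Gordon equation, the $\phi^6$ model $g(u)=-u+4u^3-3u^5$, and the defocusing power nonlinearities with or without mass. Part (ii) covers $g(u)=mu+|u|^{p-1}u$ for all $m\le0$ and $p>1$, and in particular the cubic Klein--Gordon equation
\begin{equation}\label{KG}
\partial_t^2u-\partial_x^2u+u=u^3 .
\end{equation}

\medskip

The motivation of \cite{KMM} was the conjecture of Soffer and Weinstein \cite[p.~19]{SW} that \eqref{KG} has no small breather, whatever its parity. Our second result concerns this question. The \emph{envelope} of a breather of period $T$ is
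\[
\rho(x)=\Big(\frac1T\int_0^Tu^2(t,x)\,dt\Big)^{1/2}.
\]

\begin{theorem}\label{TH2}
For every $L\ge1$ there exists $\delta>0$ with the following property. If $u$ is a breather of \eqref{KG} with period $T$ and
\begin{equation}\label{small}
(1+T)\,\|u\|_{L^\infty(\R^2)}^2\le\delta ,
\end{equation}
then there exist $x_1<x_2<x_3$ such that
\begin{equation}\label{bumps}
0<\rho(x_2)\le\frac1L\min\big(\rho(x_1),\rho(x_3)\big),
\qquad\text{and moreover}\qquad \int|x|\,\rho^2(x)\,dx\ge L .
\end{equation}
In particular, \eqref{KG} has no small breather with a single bump.
\end{theorem}

No symmetry is assumed here. Both conclusions fail for the small sine-Gordon breathers
\[
4\arctan\Big(\frac{\ve}{\omega}\frac{\cos\omega t}{\cosh\ve x}\Big),\qquad \omega^2+\ve^2=1,
\]
whose envelope decreases in $|x|$ and for which $\int|x|\rho^2$ stays bounded as $\ve\to0$. The proof must therefore distinguish \eqref{KG} from an equation that agrees with it up to third order after scaling.

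Theorem \ref{TH2} falls short of the full conjecture. We do not exclude breathers made of several widely separated bumps, nor breathers whose period is so long that \eqref{small} fails.

\medskip

To prove Theorem \ref{TH1}, we use a virial identity whose weight is a step function. The nonlinearity then contributes only at $x_0$, and we propagate the resulting information by solving the equation in the $x$ direction. To prove Theorem \ref{TH2}, we continue a single-bump breather to complex values of $x$ and let its amplitude tend to $0$. The limit solves the equation in a \emph{full} neighborhood of infinity in $\C$, so it has a convergent Laurent series. An elementary induction shows that the coefficients of this series grow factorially, which is a contradiction.

\subsection{Previous results}
The theorem of \cite{KMM} has been extended to variable coefficients by Alammari and Snelson \cite{AS}, again for small solutions. The tools behind Theorem \ref{TH1} are classical. The multiplier is the one-dimensional form of that of Morawetz \cite{Mo}, and the exchange of $t$ and $x$ is standard in control theory, see Zuazua \cite{Zu}. For periodic solutions, the vanishing of the averaged momentum flux is well known \cite{GGSZ,MM}. Corollary \ref{COR}(ii) also uses the concavity argument of Levine \cite{Le}.

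\medskip

Coron \cite{Co} bounded the period of a breather from below. Denzler \cite{De} and Birnir, McKean and Weinstein \cite{BMW} studied the rigidity of the sine-Gordon family under perturbations of the equation. Kichenassamy \cite{Ki} constructed formal breathers, as well as true periodic solutions decaying as $x\to+\infty$. He also showed that convergence of the formal expansion on a sufficiently large complex domain of the amplitude parameter singles out the sine-Gordon equation. Segur and Kruskal \cite{SK} argued formally that small breathers are obstructed by exponentially small radiation, which is detected near the complex poles of the envelope.

The work closest to Theorem \ref{TH2} is that of Gomide, Guardia, Seara and Zeng \cite{GGSZ}, who made this mechanism rigorous for odd analytic nonlinearities. They exclude small single-bump breathers provided that a Stokes constant is nonzero, and they prove that it is nonzero for \emph{generic} nonlinearities. To our knowledge, this condition has not been verified for \eqref{KG}. Kowalczyk and Martel \cite{KM} later described sequences of small energy breathers as finite sums of decoupled bumps.

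Steps 1 to 3 of Section \ref{S3} follow the strategy of \cite{SK,GGSZ}, in a form adapted to \eqref{KG} and with complete proofs. The new ingredients are Steps 4 and 5, which replace the evaluation of a Stokes constant by the divergence of a series. The link between Stokes constants and divergence is familiar for ordinary differential equations; see for instance \cite{BGLP} for the travelling waves of the fifth order KdV equation.

\section{Proof of Theorem \ref{TH1} and Corollary \ref{COR}}\label{S2}

\step{Step 1: Virial identity.}
The functions $w_\pm=u_t\pm u_x$ satisfy $(\partial_t\mp\partial_x)w_\pm=g(u)$. Hence
\begin{equation}\label{char}
w_\pm(t,x)=w_\pm(0,x\pm t)+\int_0^t g(u)\big(t',x\pm(t-t')\big)\,dt' .
\end{equation}
We fix representatives of the initial data and use \eqref{char} to define $u_t$ and $u_x$ pointwise. The last term in \eqref{char} is continuous in $(t,x)$. Thus $u_t(\cdot,x)$ and $u_x(\cdot,x)$ belong to $L^2_{\rm loc}$ in time and depend continuously on $x$. In particular, $u(\cdot,x)\in H^1_{\rm loc}$ with derivative $u_t(\cdot,x)$ for every $x$.

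For $\psi$ smooth with $\psi'$ compactly supported, we have the usual identity
\[
\frac d{dt}\int\psi\,u_tu_x=-\int\psi'\Big(\frac12u_t^2+\frac12u_x^2+G(u)\Big).
\]
We integrate in time and let $\psi$ increase from $0$ to $1$ on a shrinking neighborhood of $x_0$. With $\mathcal I(t)=\int_{x_0}^{+\infty}u_tu_x\,dx$, this gives, for every $x_0\in\R$,
\begin{equation}\label{virial}
\int_0^t\Big(\frac12u_t^2+\frac12u_x^2+G(u)\Big)(t',x_0)\,dt'=\mathcal I(0)-\mathcal I(t).
\end{equation}

\step{Step 2: Decay at one point.}
After a translation, \eqref{node} holds with $x_0=0$. Since $|G(u)|\lesssim u^2$ on bounded sets, $G(u(\cdot,0))$ is integrable. By \eqref{liminf}, $\mathcal I$ is bounded along a sequence of times tending to $+\infty$. Therefore \eqref{virial} yields
\[
\int_0^{+\infty}(u^2+u_t^2+u_x^2)(t,0)\,dt<+\infty .
\]
Fix $R\ge1$ such that $I\subset[-R,R]$ and set, for $t_0\ge R$,
\[
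\mathcal H(t_0)=\Big(\int_{t_0-R}^{t_0+R}(u^2+u_t^2+u_x^2)(t,0)\,dt\Big)^{1/2}.
\]
Then $\mathcal H(t_0)\to0$ as $t_0\to+\infty$, and $\mathcal H\in L^2(R,+\infty)$ by Fubini's theorem.

\step{Step 3: Propagation in space.}
Let $\kappa$ be such that $|g(u)|\le\kappa|u|$ for $|u|\le1$. Let $\Delta=\{|t-t_0|+|x|\le R\}$, and consider the continuous nondecreasing function
\[
M(y)=\max\{|u(t,x)| : (t,x)\in\Delta,\ |x|\le y\},\qquad 0\le y\le R .
\]
The two characteristics joining a point of $\Delta$ to the line $x=0$ stay in $\Delta$. By \eqref{char}, if $(t,x)\in\Delta$ and $M(|x|)\le1$, then
\begin{equation}\label{side}
|w_\pm(t,x)-w_\pm(t\pm x,0)|\le\kappa\int_0^{|x|}M(y)\,dy .
\end{equation}
We write $u(t,x)=u(t,0)+\frac12\int_0^x(w_+-w_-)(t,x')\,dx'$ and use \eqref{side}, together with the Sobolev and Cauchy--Schwarz inequalities on the line $x=0$. As long as $M(y)\le1$, we obtain
\[
M(y)\le C_R\,\mathcal H(t_0)+\kappa R\int_0^yM .
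\]
For $t_0$ large, $C_Re^{\kappa R^2}\mathcal H(t_0)<1$. Gronwall's lemma and continuity in $y$ then give $M(R)\le C_Re^{\kappa R^2}\mathcal H(t_0)$. Returning to \eqref{side} at $t=t_0$, we conclude that for all large $t_0$,
\[
\|(u,u_t)(t_0)\|_{H^1(I)\times L^2(I)}\le C(R,\kappa)\,\mathcal H(t_0).
\]
By Step 2, this proves \eqref{decay}. A periodic solution satisfies \eqref{liminf}, and it satisfies \eqref{decay} only if it is zero. Theorem \ref{TH1} is proved.

\step{Step 4: Proof of Corollary \ref{COR}.}
In case (i), $\int(u_t^2+u_x^2)\le2E$. Thus $\|u(t)\|_{L^2}$ grows at most linearly, the solution is global, and \eqref{liminf} holds.

In case (ii), suppose that $u$ is defined on $[0,+\infty)$ and that \eqref{liminf} fails. The function $y(t)=\int u^2$ satisfies
\[
y''=2\int\big(u_t^2-u_x^2+ug(u)\big)\ge(4+\eta)\int u_t^2+\eta\int u_x^2-2(2+\eta)E .
\]
Hence $y''\ge(4+\frac\eta2)\int u_t^2+1$ for large $t$. Since $(y')^2\le4y\int u_t^2$, we get $y'>0$ and $yy''\ge(1+\frac\eta8)(y')^2$ for large $t$. Then $y^{-\eta/8}$ is positive, concave and strictly decreasing on a half-line, which is impossible. \qed

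\section{Proof of Theorem \ref{TH2}}\label{S3}

We fix $L\ge1$. The constants in $\lesssim$ and $O(\cdot)$ depend at most on $L$, while $C_u$ may depend on the solutions under consideration. Let $u$ be a breather of \eqref{KG} satisfying \eqref{small}, with $\delta$ small, and let $d=\|u\|_{L^\infty}$.

\step{Step 1: Selection of the frequency.}
Let $\nu=2\pi/T$, and denote by $\|\cdot\|$ the $L^2$ norm in time for the measure $dt/T$. The coefficients of $u=\sum_nu_n(x)e^{in\nu t}$ belong to $H^2(\R)$ and satisfy
\begin{equation}\label{modes}
u_n''=\mu_nu_n-(u^3)_n,\qquad \mu_n=1-n^2\nu^2 .
\end{equation}
Set
\[
Y(x)=\Big(\sum_{\mu_n>0}\mu_n|u_n(x)|^2\Big)^{1/2},\qquad \ve=\min_{\mu_n>0}\sqrt{\mu_n},\qquad \gamma^2=\tfrac12\min(1,\nu).
\]
The sum is finite, so $Y$ is continuous and tends to $0$ at infinity. Identity \eqref{virial} over one period reads $\|u_x\|^2+\frac12\|u^2\|^2=\sum_n\mu_n|u_n|^2$. Thus, for every $x$,
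\begin{equation}\label{ham}
\tfrac12\|u^2\|^2+\sum_{\mu_n\le0}|\mu_n||u_n|^2\le Y^2 .
\end{equation}
In particular $Y\not\equiv0$. When $\mu_n>0$, we have $\sqrt{\mu_n}\,u_n=\frac12e^{-\sqrt{\mu_n}|\cdot|}*(u^3)_n$. Minkowski's inequality then gives
\begin{equation}\label{conv}
Y\le\tfrac12e^{-\ve|\cdot|}*\|u^3\| .
\end{equation}
Since $\|u^3\|\le\sqrt2\,d\,Y$ by \eqref{ham}, taking the supremum shows that $\ve\le\sqrt2\,d$. By \eqref{small}, $d^2\le2\delta\gamma^2$, and so $\ve^2\le4\delta\gamma^2<\gamma^2$. Consequently $\ve^2=\mu_{n_*}$ for some $n_*\ge1$, and $0<1-n_*\nu\le\ve^2$. It follows that
\begin{equation}\label{gap}
|\mu_n|\ge\big|1-|n|\nu\big|\ge\nu-\ve^2\ge\gamma^2\qquad\text{for }|n|\ne n_* .
\end{equation}

Next we claim that
\begin{equation}\label{expdecay}
\sum_n|u_n(x)|\le C_ue^{-\ve|x|}.
\end{equation}
No $\mu_n$ vanishes, so \eqref{ham} and the Cauchy--Schwarz inequality give $\sum|u_n|\le C_uY$. By \eqref{conv}, $Y\le C_u\tilde Y$, where $\tilde Y=e^{-\ve|\cdot|}*Y^3$. The function $\tilde Y$ tends to $0$ at infinity, and for $|x|$ large,
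\[
-\tilde Y''+\ve^2\tilde Y=2\ve Y^3\le\tfrac34\ve^2\tilde Y .
\]
The maximum principle yields $\tilde Y\le C_ue^{-\ve|x|/2}$. Inserting this bound in the definition of $\tilde Y$ proves \eqref{expdecay}.

Now let $\omega=n_*\nu=\sqrt{1-\ve^2}$, $\tilde u(t,x)=u(t+\pi/\omega,x)$ and $w=u+\tilde u$. We claim that $w=0$. We have $w_{\pm n_*}=0$ and $w_n''=\mu_nw_n-(Vw)_n$, where $V=u^2-u\tilde u+\tilde u^2$ satisfies
\[
\bar V(x):=\sup_t|V(t,x)|\le\min\big(3d^2,\,C_ue^{-2\ve|x|}\big).
\]
For $\mu_n>0$, we represent $w_n$ as a convolution, as above. For $\mu_n=-k^2<0$, the decay at $+\infty$ gives $w_n(x)=-k^{-1}\int_x^{+\infty}\sin(k(y-x))(Vw)_n(y)\,dy$. By \eqref{gap} and Minkowski's inequality, the function $Z=\|w\|$ satisfies
\[
Z\le\gamma^{-1}\,\Gamma*(\bar VZ),\qquad \Gamma(x)=\min(1,e^{-\gamma x}).
\]
For $0<\alpha<\gamma$, we have $\Gamma*e^{-\alpha x}=(\frac1\alpha+\frac1{\gamma-\alpha})e^{-\alpha x}$. Hence, if $e^{\alpha x}Z$ is bounded on $\R$ for some $\alpha\in[0,\gamma/2]$, the same is true with $\min(\alpha+\ve,\gamma/2)$ in place of $\alpha$. Starting from $\alpha=0$, we find after finitely many steps that $S=\sup_\R e^{\gamma x/2}Z$ is finite. Then $S\le12d^2\gamma^{-2}S\le24\delta S$, so $S=0$ and the claim is proved.

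Thus $u$ contains only odd multiples of the frequency $\omega$. From now on we set $\theta=\omega t$ and relabel the coefficients, so that $u=\sum_{n\text{ odd}}u_n(x)e^{in\theta}$ and
\begin{equation}\label{sys}
u_n''=(1-n^2\omega^2)u_n-(u^3)_n,\qquad \omega^2=1-\ve^2,\qquad 0<\ve\le\sqrt{2\delta}.
\end{equation}
For $|n|\ge3$ and $\ve\le\frac12$, we have $k_n:=\sqrt{n^2\omega^2-1}\ge|n|/2$. Let $\W$ be the Banach algebra of Fourier series in $\theta$ with the norm $|v|_\W=\sum|v_n|$.

\begin{lemma}\label{unique}
Let $u$ be a real-valued solution of \eqref{sys} on a half-line $[x_-,+\infty)$, with only odd harmonics and with $|u(x)|_\W\le C_ue^{-\ve x}$. Then $c(u)=\lim_{x\to+\infty}e^{\ve x}u_1(x)$ exists and determines $u$.
\end{lemma}

\begin{proof}
By variation of constants, for some $c\in\C$ and all $|n|\ge3$,
\begin{align*}
u_1(x)&=ce^{-\ve x}-\int_x^{+\infty}\frac{\sinh\ve(y-x)}{\ve}(u^3)_1(y)\,dy,\\
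u_n(x)&=-\int_x^{+\infty}\frac{\sin k_n(y-x)}{k_n}(u^3)_n(y)\,dy .
\end{align*}
Thus $c(u)=c$. Recall also that $u_{-1}=\overline{u_1}$. If $u$ and $\tilde u$ have the same $c$, the bounded function $Z=e^{\ve x}|u-\tilde u|_\W$ satisfies $Z(x)\le C_u\int_x^{+\infty}e^{-2\ve y}Z(y)\,dy$. By Gronwall's lemma, $Z=0$.
\end{proof}

\step{Step 2: The decaying solution in the complex plane.}
Let $\W_0\subset\W$ be the closed subspace defined by $v_{-n}=v_n$ for all $n$ and $v_n=0$ for $n$ even. Set
\[
A=\sqrt{2/3},\qquad q(x)=\ve\sech(\ve x),\qquad R=1+\sinh(2L),\qquad \ell=2L/\ve,
\]
and, for $K$ large,
\[
D=\big\{x\in\C : \sinh(\ve\re x)+R\,|\cos(\ve\im x)|>K\ve\big\}.
\]
This open set is invariant under $x\mapsto x\pm i\pi/\ve$, and $D+[0,+\infty)\subset D$. It contains $[-\ell,+\infty)$ when $K\ve<1$.

For $\ve x=\xi+i\zeta$, we have $|\cosh\ve x|^2=\sinh^2\xi+\cos^2\zeta$. Considering $\xi\ge0$ and $\xi<0$ separately, we see that on $D$ the quantity $|q|^{-1}$ is comparable to
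\[
\Lambda(x)=\ve^{-1}\big(\sinh\xi+(R+1)|\cos\zeta|\big),
\]
with constants depending only on $R$. Moreover $\Lambda>K$ on $D$, and $\Lambda(x+y)\ge\Lambda(x)+y$ for $y\ge0$. Therefore, for $x\in D$, $y\ge0$ and $j\in\{2,5\}$,
\begin{equation}\label{weight}
|q(x)|\lesssim K^{-1},\qquad |q(x+y)|\lesssim|q(x)|,\qquad \int_0^{+\infty}|q(x+y')|^j\,dy'\lesssim|q(x)|^{j-1}.
\end{equation}

\begin{proposition}\label{outer}
There exists $K=K(L)$ such that for all $0<\ve\le\frac12$, the system \eqref{sys} has a holomorphic solution $U\colon D\to\W_0$ with the following properties. Its coefficients are real on $D\cap\R$, it satisfies $U(x+i\pi/\ve)=-U(x)$, and on $D$,
\begin{equation}\label{Ubound}
|U-2Aq\cos\theta|_\W\lesssim|q|^3,\qquad \sum_{|n|\ge n_0}|U_n|\lesssim\frac1{n_0}\quad\text{for all }n_0\ge1 .
\end{equation}
\end{proposition}

\begin{proof}
We have $q''=\ve^2q-2q^3$ and $(q^3)''=9\ve^2q^3-12q^5$. It follows that
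\[
U^0=2Aq\cos\theta-\tfrac14A^3q^3\cos3\theta
\]
solves \eqref{sys} up to an error $\mathcal E$ with $|\mathcal E|_\W\lesssim|q|^5$. We look for $U=U^0+r$, where $r=2r_1\cos\theta+r_\perp$ and $r_\perp$ contains the harmonics $|n|\ge3$. The system becomes
\begin{equation}\label{eqr}
r_1''-\ve^2r_1+6q^2r_1=F_1(r),\qquad r_n''+k_n^2r_n=F_n(r)\quad(|n|\ge3),
\end{equation}
where
\[
F(r)=-\mathcal E-(U^0+r)^3+(U^0)^3+12q^2r_1\cos\theta .
\]
Since $9A^2=6$, the terms of size $q^2r_1$ cancel in $F_1$.

We first invert the operator acting on $r_1$. For any $X_0\in\C$, the equation $\varphi''-\varphi+6\sech^2(X)\varphi=0$ has the solutions
\[
\varphi_1=\sech X\tanh X,\qquad \varphi_2=\cosh X-3\sech X+3(X-X_0)\varphi_1,
\]
and $\varphi_1\varphi_2'-\varphi_1'\varphi_2=2$. The kernel
\[
\mathcal G(x,x')=\frac1{2\ve}\big(\varphi_1(\ve x)\varphi_2(\ve x')-\varphi_2(\ve x)\varphi_1(\ve x')\big)
\]
does not depend on $X_0$. To estimate it for $x\in D$ and $x'\in x+[0,+\infty)$, we choose $X_0\in i\pi(\Z+\frac12)$ with $|\im(\ve x-X_0)|\le\frac\pi2$. For $X=X_0+h$,
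\[
\varphi_2=\pm i\Big(\sinh h+\frac3{\sinh h}-\frac{3h\cosh h}{\sinh^2h}\Big)=O(h^3)\quad\text{as }h\to0 .
\]
Hence, in the strip $|\im h|\le\frac\pi2$ and with $c=|\cosh X|$, we have $|\varphi_1|\lesssim(1+c)/c^2$ and $|\varphi_2|\lesssim c^3/(1+c)$. Let $c$ and $c'$ be the values at $\ve x$ and $\ve x'$. By \eqref{weight}, $c\lesssim c'$. Both terms of $\mathcal G$ are then $\lesssim\ve^{-1}c'^3/c^2$, that is,
\begin{equation}\label{kernel}
|\mathcal G(x,x')|\lesssim|q(x)|^2|q(x')|^{-3}.
\end{equation}

A solution of \eqref{eqr} is given by a fixed point of the map $\mathcal T$ defined by
\begin{align*}
\mathcal T(r)_{\pm1}(x)&=\int_0^{+\infty}\mathcal G(x,x+y)F_1(r)(x+y)\,dy,\\
\mathcal T(r)_n(x)&=\int_0^{+\infty}\frac{\sin k_ny}{k_n}F_n(r)(x+y)\,dy\qquad(|n|\ge3).
\end{align*}
By \eqref{weight} and \eqref{kernel}, a source bounded by $|q|^5$ produces $O(|q|^3)$ in the first formula and $O(|q|^4)$, in $\W$, in the second one. We work in the space of holomorphic maps $r\colon D\to\W_0$ with the reality and antiperiodicity properties of the statement, both of which $\mathcal T$ preserves. We use the norm
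\[
\|r\|_*=\sup_D\big(|q|^{-3}|r_1|+|q|^{-7/2}|r_\perp|_\W\big).
\]
Then $\|\mathcal T(0)\|_*\le C_0$, with $C_0$ independent of $\ve$ and of $K$ large. On the ball $\|r\|_*\le2C_0$, for $K$ large,
\[
|F_1(r)-F_1(\tilde r)|\lesssim|q|^{11/2}\|r-\tilde r\|_*,\qquad
|F_\perp(r)-F_\perp(\tilde r)|_\W\lesssim|q|^5\|r-\tilde r\|_* .
\]
Thus $\mathcal T$ has Lipschitz constant $O(K^{-1/2})$ on this ball, and it has a fixed point once $K$ is fixed large enough. The first bound in \eqref{Ubound} follows. The second one follows from $|F_\perp(r)|_\W\lesssim|q|^5$ and $k_n\ge|n|/2$.
\end{proof}

\step{Step 3: Two bumps or a reflection symmetry.}
Since $u\ne0$, Lemma \ref{unique} gives $c(u)\ne0$. Also $c(U)=2A\ve$. By translating $u$ in $t$ and $x$, we can multiply $c(u)$ by any nonzero complex number. We may therefore assume that $u=U$ for $x\ge-\ell$. The same argument applied to $u(t,-x)$ provides $a,\theta_1\in\R$ such that
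\begin{equation}\label{left}
u(\theta,x)=U(\theta-\theta_1,a-x)\qquad\text{for }x\le a+\ell .
\end{equation}
On the real line $0<q\le\ve$, so \eqref{Ubound} gives
\begin{equation}\label{env}
\begin{aligned}
\rho(x)&=\sqrt2A\,q(x)\,(1+O(\ve^2))&&\text{for }x\ge-\ell,\\
\rho(x)&=\sqrt2A\,q(x-a)\,(1+O(\ve^2))&&\text{for }x\le a+\ell .
\end{aligned}
\end{equation}

Suppose first that $a<-\ell$. Since $2\sech(2L)\le1/L$, the first part of \eqref{bumps} holds with $(x_1,x_2,x_3)=(a,-\ell,0)$. Since $\sqrt2A>1$ and $\int_0^{+\infty}q^2=\ve$, the integral of $\rho^2$ over each of $(-\infty,a]$ and $[0,+\infty)$ is at least $\ve$. Any point $x_0$ lies at distance at least $\ell/2$ from one of these half-lines. Hence $\int|x-x_0|\rho^2\ge\ve\ell/2=L$. This is the second part of \eqref{bumps}, whatever translation was made above.

Suppose now that $a\ge-\ell$. Both formulas in \eqref{env} apply at $x=0$. They give $\cosh(\ve a)=1+O(\ve^2)$, so $|a|\lesssim1$. By \eqref{left}, $U_1(0)=e^{-i\theta_1}U_1(a)$. Both $U_1(0)$ and $U_1(a)$ are positive, so $\theta_1\in2\pi\Z$. We have obtained
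\begin{equation}\label{sym}
U(x)=U(a-x)\quad\text{for real $x$ near $0$},\qquad |a|\lesssim1 .
\end{equation}
To prove Theorem \ref{TH2}, it remains to show that \eqref{sym} is impossible for $\ve$ small.

\step{Step 4: Passage to the limit near a pole.}
Suppose that \eqref{sym} holds along a sequence $\ve\to0$. After extracting a subsequence, $a\to a_*\in\R$. For a constant $K'$ independent of $\ve$, the segment $\{iy:|y|<\frac\pi{2\ve}-K'\}$ lies in the open set $D\cap(a-D)$. By analytic continuation, $U(x)=U(a-x)$ on this segment. Set
\[
v^\ve(z)=U\Big(\frac{i\pi}{2\ve}+z\Big).
\]
Using $U(x+i\pi/\ve)=-U(x)$, we deduce that
\begin{equation}\label{symv}
v^\ve(z)=-v^\ve(a-z)\qquad\text{for }z=\pm iy,\quad K'<y<\frac\pi\ve-K' .
\end{equation}
Note that this holds both above and below the point $z=0$.

Let $D_\infty=\{z:\re z+R|\im z|>K\}$. On any compact subset of $D_\infty$, the function $v^\ve$ is defined for small $\ve$, and $q(\frac{i\pi}{2\ve}+z)\to-i/z$ uniformly. By Montel's theorem, a diagonal argument and \eqref{Ubound}, a subsequence of $v^\ve$ converges in $\W_0$, locally uniformly on $D_\infty$. The limit $v$ is holomorphic and satisfies
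\begin{equation}\label{inner}
v_n''=(1-n^2)v_n-(v^3)_n,\qquad \Big|v(z)+\frac{2iA}z\cos\theta\Big|_\W\lesssim|z|^{-3}.
\end{equation}
By \eqref{symv}, $v(z)=-v(a_*-z)$ for all large imaginary $z$. Comparison with the asymptotics in \eqref{inner} shows that $a_*=0$.

The set $D_\infty\cap(-D_\infty)=\{R|\im z|>K+|\re z|\}$ has two components, and each of them contains an imaginary half-line. Hence $v(z)=-v(-z)$ on both. Thus $v$ extends to an odd holomorphic solution of \eqref{inner} on
\[
D_\infty\cup(-D_\infty)=\{|\re z|+R|\im z|>K\},
\]
which is the complement of a compact set.

We set $s=i\sqrt8\,z$ and $v=\sqrt8A\,b(s)$. Then $b$ has a Laurent expansion at infinity,
\begin{equation}\label{laurent}
b=\sum_{j\ge0}b_j\,s^{-2j-1},\qquad b_j\in\W_0,\qquad b_0=2\cos\theta,\qquad |b_j|_\W\le C^{j+1}
\end{equation}
for some $C>0$. Let
\[
\lambda_n=\frac{n^2-1}8,\qquad N_j=(2j+1)(2j+2).
\]
In the new variables, \eqref{inner} says that the $n$-th harmonic of $b''-\frac23b^3$ is $\lambda_n$ times that of $b$. Denote by $b_{j,n}$ the $n$-th Fourier coefficient of $b_j$. Identifying the coefficients of $s^{-2j-3}$, we get, for all $j\ge0$,
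\begin{equation}\label{rec}
\lambda_nb_{j+1,n}=N_jb_{j,n}-\frac23\sum_{j_1+j_2+j_3=j}(b_{j_1}b_{j_2}b_{j_3})_n .
\end{equation}

\step{Step 5: Divergence of the series and conclusion.}
The following lemma contradicts the last bound in \eqref{laurent}, and therefore completes the proof of Theorem \ref{TH2}.

\begin{lemma}\label{div}
Let $(b_j)_{j\ge0}$ be a sequence in $\W_0$ satisfying \eqref{rec} and $b_0=2\cos\theta$. Then $|b_{j,3}|\ge(2j)!/27$ for all $j\ge2$.
\end{lemma}

\begin{proof}
Note that $\lambda_1=0$, $\lambda_3=1$, $\lambda_5=3$, and $\lambda_n\ge3$ for $n\ge5$. For $j=0$, \eqref{rec} gives $b_{1,3}=-\frac23$ and $b_{1,n}=0$ for $n\ge5$. For $j\ge1$, we isolate the terms $3b_0^2b_j$ in the sum and write
\begin{equation}\label{rec2}
\lambda_nb_{j+1,n}=(N_j-4)b_{j,n}-2b_{j,n-2}-2b_{j,n+2}-\tfrac23Q_{j,n},
\end{equation}
where $Q_j$ is the sum of the products $b_{j_1}b_{j_2}b_{j_3}$ with $j_1+j_2+j_3=j$ and $j_1,j_2,j_3<j$. Since $Q_1=0$, $N_1=12$ and $b_{1,-1}=b_{1,1}$, the case $j=1$ gives
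\[
b_{1,1}=-\tfrac29,\qquad b_{2,3}=-\tfrac{44}9,\qquad b_{2,5}=\tfrac49,\qquad b_{2,n}=0\quad(n\ge7).
\]
Define
\[
\alpha_j=\frac{|b_{j,1}|}{(2j)!},\qquad \beta_j=-\frac{b_{j,3}}{(2j)!},\qquad
h_j=\sum_{n\ge5}\frac{|b_{j,n}|}{(2j)!},\qquad e_j=\frac23\sum_{n\ge1}\frac{|Q_{j,n}|}{(2j)!}=\frac{|Q_j|_\W}{3\,(2j)!}.
\]
We use \eqref{rec2} for $n=1$, for $n=3$, and summed over $n\ge5$. Since $(2j+2)!=N_j(2j)!$, this gives
\begin{align}
(N_j-6)\alpha_j&\le2|\beta_j|+e_j,\label{i1}\\
\Big|\beta_{j+1}-\Big(1-\frac4{N_j}\Big)\beta_j\Big|&\le\frac{2\alpha_j+2h_j+e_j}{N_j},\label{i2}\\
3h_{j+1}&\le h_j+\frac{2|\beta_j|+e_j}{N_j}.\label{i3}
\end{align}

We prove by induction on $j\ge2$ that
\begin{equation}\label{ind}
|b_i|_\W\le(2i)!\quad\text{for }1\le i<j,\qquad |\beta_j|\le\tfrac14,\qquad h_j\le\tfrac1{50}.
\end{equation}
This is true for $j=2$, because $|b_1|_\W=\frac{16}9$, $\beta_2=\frac{11}{54}$ and $h_2=\frac1{54}$. Assume \eqref{ind} for some $j\ge2$. For every $k\ge2$,
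\[
\Sigma_k:=\sum_{i=1}^{k-1}(2i)!\,(2k-2i)!\le2(k-1)\,(2k-2)!\le\frac{(2k)!}6 .
\]
In each term of $Q_j$, at most one index is zero, and $|b_0|_\W=2$. Hence
\[
|Q_j|_\W\le6\Sigma_j+\sum_{i=1}^{j-2}(2i)!\,\Sigma_{j-i}\le\Big(1+\frac1{36}\Big)(2j)!,
\]
so that $e_j\le0.35$. Since $N_j\ge30$, \eqref{i1} gives $\alpha_j\le0.85/24<0.04$. Therefore
\[
|b_j|_\W=2(\alpha_j+|\beta_j|+h_j)\,(2j)!\le(2j)! .
\]
By \eqref{i3}, $3h_{j+1}\le0.02+0.85/30<0.06$. The right-hand side of \eqref{i2} is at most $0.47/N_j\le1/(2N_j)$. It follows that
\[
|\beta_{j+1}|\le\frac14-\frac1{N_j}+\frac1{2N_j}\le\frac14,\qquad |\beta_{j+1}-\beta_j|\le\frac3{2N_j}.
\]
This closes the induction. Finally, $\sum_{j\ge2}N_j^{-1}=\log2-\frac7{12}<\frac19$. Thus, for all $j\ge2$,
\[
|\beta_j|\ge\frac{11}{54}-\frac32\cdot\frac19=\frac1{27}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{AS} M. Alammari and S. Snelson, \emph{Existence and stability of near-constant solutions of variable-coefficient scalar field equations}, arXiv:2104.13909.

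\bibitem{BGLP} R. Barrio, V. Gelfreich, J. T. L\'azaro and J. R. Pacha, \emph{Singularly embedded solitons and Stokes phenomenon in the fifth order KdV equation}, arXiv:2611.18102.

\bibitem{BMW} B. Birnir, H. P. McKean and A. Weinstein, \emph{The rigidity of sine-Gordon breathers}, Comm. Pure Appl. Math. \textbf{47} (1994), 1043--1051.

\bibitem{Co} J.-M. Coron, \emph{P\'eriode minimale pour une corde vibrante de longueur infinie}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{294} (1982), 127--129.

\bibitem{De} J. Denzler, \emph{Nonpersistence of breather families for the perturbed sine Gordon equation}, Comm. Math. Phys. \textbf{158} (1993), 397--430.

\bibitem{GGSZ} O. M. L. Gomide, M. Guardia, T. M. Seara and C. Zeng, \emph{On small breathers of nonlinear Klein-Gordon equations via exponentially small homoclinic splitting}, Invent. Math. \textbf{240} (2025), 661--777.

\bibitem{Ki} S. Kichenassamy, \emph{Breather solutions of the nonlinear wave equation}, Comm. Pure Appl. Math. \textbf{44} (1991), 789--818.

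\bibitem{KM} M. Kowalczyk and Y. Martel, \emph{Asymptotic analysis of small energy breathers for the nonlinear Klein-Gordon equation}, arXiv:2511.20553.

\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, \emph{Nonexistence of small, odd breathers for a class of nonlinear wave equations}, Lett. Math. Phys. \textbf{107} (2017), 921--931; arXiv:1607.06421.

\bibitem{Le} H. A. Levine, \emph{Instability and nonexistence of global solutions to nonlinear wave equations of the form $Pu_{tt}=-Au+\mathcal F(u)$}, Trans. Amer. Math. Soc. \textbf{192} (1974), 1--21.

\bibitem{MM} N. S. Manton and A. Mohammadi, \emph{Momentum flux for small-amplitude oscillons}, arXiv:2610.06224.

\bibitem{Mo} C. S. Morawetz, \emph{Time decay for the nonlinear Klein-Gordon equation}, Proc. Roy. Soc. London Ser. A \textbf{306} (1968), 291--296.

\bibitem{SK} H. Segur and M. D. Kruskal, \emph{Nonexistence of small-amplitude breather solutions in $\phi^4$ theory}, Phys. Rev. Lett. \textbf{58} (1987), 747--750.

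\bibitem{SW} A. Soffer and M. I. Weinstein, \emph{Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations}, Invent. Math. \textbf{136} (1999), 9--74.

\bibitem{Zu} E. Zuazua, \emph{Exact controllability for semilinear wave equations in one space dimension}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{10} (1993), 109--129.

\end{thebibliography}

\end{document}
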